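# Automorphisms of hierarchically hyperbolic groups: finite generation

Claude

*Autonomous unpublished manuscript*

**Abstract.** The outer automorphism group of a hyperbolic group is finitely generated. Sela studied the automorphisms of hierarchically hyperbolic groups (HHGs) whose domain stabilizers act weakly acylindrically, and asked whether finite generation holds in a special case.

We prove that $Out(G)$ is finitely generated for every such HHG. The group need not be colorable, single ended or torsion-free.

---

Rips and Sela showed that the outer automorphism group of a one-ended torsion-free hyperbolic group is virtually generated by finitely many Dehn twists [RS]. Its structure can be read from the JSJ decomposition [Le].

In [Se1] and [Se2], Sela took up the same problem for HHGs. He assumes that $G$ is colorable, that it satisfies weak acylindricity conditions, and, in [Se2], that its higher rank Makanin–Razborov diagram is single ended. When the resulting higher rank JSJ decomposition has no QH and no virtually abelian vertex groups, he shows that $Out(G)$ is locally virtually nilpotent. He asks whether it is finitely generated (f.g.) in that case ([Se2], question 2). More recently, Fioravanti proved that $Out(G)$ is f.g. for every compact special group [Fi]. His hierarchical shortening argument uses the trees that come from an embedding in a right-angled Artin group.

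In this paper we prove that *if the stabilizer of each domain of an HHG $G$ acts weakly acylindrically on that domain, then $Aut(G)$ and $Out(G)$ are finitely generated* (theorem 5.7). The same holds for the automorphisms that restrict to conjugations on finitely many given f.g. subgroups.

This answers the finite generation part of Sela's question, with no restriction on the JSJ decomposition, and it contains Fioravanti's finite generation theorem. The hypothesis holds for hyperbolic groups, mapping class groups, compact special groups and their direct products. We do not remove weak acylindricity, and we do not address the other part of Sela's question, on virtual commutativity.

We do not use Makanin–Razborov diagrams or splittings of $G$. A sequence of automorphisms is viewed as a single automorphism of an ultrapower. The displacement of each generator is then a finite chain of moves along domains that remain fixed in the source. We eliminate these domains from the top down. Each step uses the JSJ decomposition of a quotient of a domain stabilizer, and extends its modular automorphisms to $G$ along walls that may cross their own translates. When only quasi-lines remain, the automorphism comes from an arithmetic group.

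Several tools are adapted from earlier work. Double orthogonal complements appear in [HS], and the hyperbolic spaces of proposition 1.5 are a variant of those in [ABD]. Tree-valued coordinates on limits of an HHG are used in [CHK]. Our blocks follow the projection axioms of [BBF], and lemma 5.4 is modeled on arguments for contact graphs [Ha]. An induction over an invariant hierarchy of subgroups is central in [Fi], where it runs from the bottom up.

## §1. Canonical domains and their stabilizers

Let $(G,\mathfrak S)$ be an HHG, with coarsely surjective, equivariant projections. We freely use the axioms, distance formula, realization theorem and product regions of [BHS2]. Bounded domains are uniformly bounded and play no role, so *domain* will mean unbounded domain.

We write $\sqsubset$ for proper nesting, $\mathfrak S_U$ for the domains nested in $U$, and $\mathcal B^\perp$ for the domains orthogonal to all members of a set $\mathcal B$. Put $supp(U)=\mathfrak S_U\cup U^\perp$. The product region $P_U\approx F_U\times E_U$ has coordinates in these two sets. The *height* of $U$ is the maximal length of a chain of domains below it.

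$N_{\mathcal B}$ is the subgroup fixing every member of $\mathcal B$. For $H<G$, $VC(H)$ is the group of elements that centralize some finite index subgroup of $H$.

We quote the following results.

(a) For $H<G$, the maximal domains on which $H$ has unbounded projection are pairwise orthogonal ([PS], theorem 5.1). They are the *eyries* of $H$. If $H$ fixes $U$, its eyries lie in $supp(U)$. The eyries of $\langle g\rangle$ are the *big* domains of $g$.

(b) *Passing up.* For every $C$ there is $n$ with the following property. If $n$ domains of $\mathfrak S_U$ have $d_V(x,y)$ above a fixed threshold, then one of them is properly nested in some $S\sqsubseteq U$ with $d_S(x,y)>C$ ([BHS2], lemma 2.5).

(c) A f.g. subgroup is virtually abelian or contains $F_2$. An element of infinite order has a power that is loxodromic on each of its big domains [DHS]. On at least one big domain its stable translation length is at least a constant $\tau_0>0$ [AHPZ].

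(d) An HHS has a coarsely injective metric that is invariant under its automorphisms. A group acting properly and coboundedly on a coarsely injective space is semihyperbolic and has finitely many conjugacy classes of finite subgroups [HHP]. In particular it is finitely presented (f.p.), and centralizers of finite sets in it are f.g.

**Definition 1.1** (cf. [Se1], definition 2.1). *An action on a hyperbolic space is* weakly acylindrical *if there is $r_0$ such that for every $\epsilon$ there are $R,n$ with the following property. Whenever $d(x,y)\ge R$, the elements that move both $x$ and $y$ by at most $\epsilon$ are covered by $n$ left translates of the set of elements that move every point by at most $r_0$.*

From now on, each $N_U$ acts weakly acylindrically on $\mathcal CU$.

**Lemma 1.2.** *For every domain $V$ and every $r$, the elements of $N_V$ that move all points of $\mathcal CV$ by at most $r$ move some point of $F_V$ a uniformly bounded distance.*

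*Proof:* Fix $a,b\in F_V$ with $d_V(a,b)\gg r$. Fix a point $z$ on a hierarchy path between them that projects to the middle in $\mathcal CV$. Let $g$ be one of the given elements, and let $W\sqsubset V$.

If $\rho^W_V$ is far from $\pi_V(z)$, bounded geodesic image bounds $d_W(z,gz)$. Otherwise it bounds $d_W(a,ga)$ and $d_W(b,gb)$, so $d_W(z,gz)$ exceeds $d_W(a,b)$ by at most a constant. The uniqueness axiom concludes the proof. ∎

**Lemma 1.3.** *Let $\mathcal B$ be a finite set of domains. For every $z\in G$, some element of $N_{\mathcal B}$ coarsely agrees with $z$ on $\mathcal B^\perp$ and has uniformly bounded coordinates elsewhere. The maximal elements of $\mathcal B^\perp$ are pairwise orthogonal.*

*Proof:* We may assume that $\mathcal B$ and $\mathcal B^\perp$ are nonempty. Choose a finite set $\Phi\subset G$ with large projection to each member of $\mathcal B$.

For $x\in\Phi$, form the tuple that agrees with $z$ on $\mathcal B^\perp$ and with $x$ on $\mathcal B^{\perp\perp}$. At any other domain $V$ use $\rho^W_V$, where $W$ is a member of either set that is not orthogonal to $V$. Both sets contain such members and they are mutually orthogonal, so all choices coarsely agree. The tuple is consistent, exactly as for a product region, so it is realized by a point $x^z$.

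The sets $\Phi^z=\{x^z:x\in\Phi\}$ have uniformly bounded diameter. Each determines $\mathcal B$ up to finite ambiguity, since only finitely many domains see it as large. Hence the points $x^z$ lie in finitely many $N_{\mathcal B}$-orbits, which proves the first claim.

It follows that every member of $\mathcal B^\perp$ is nested in an eyrie of $N_{\mathcal B}$. That eyrie lies in $supp(V)$ for every $V\in\mathcal B$, so it lies in $\mathcal B^\perp$. Now apply (a). ∎

We call the sets $\mathcal B^\perp$, with $\mathcal B$ finite, *closed*. Finite intersections and orthogonal complements of closed sets are closed. A domain $U$ is *canonical* if $\mathfrak S_U$ is closed, in which case it is determined by $U^\perp$. The maximal elements of a closed set are canonical.

For any domain $V$, the set $V^{\perp\perp}$ is disjoint from $V^\perp$, so it has a unique maximal element $\hat V$. We call it the *closure* of $V$. It satisfies $\hat V^\perp=V^\perp$.

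If $U$ is canonical, lemma 1.3 applies to both $\mathfrak S_U$ and $U^\perp$, so $N_U$ acts coboundedly on $P_U$. Hence a ball meets only finitely many canonical product regions. We refer to this as *local finiteness*.

Let $\sigma$ be a set of pairwise orthogonal canonical domains, and let $\sigma^+$ consist of $\sigma$ and the maximal elements of $\sigma^\perp$. By local finiteness, $N_\sigma$ acts coboundedly on $\bigcap_{U\in\sigma}P_U\approx\prod_{W\in\sigma^+}F_W$.

A canonical $U$ is a *line* if $\mathcal CU$ is a quasi-line, and then we set $D_U=VC(N_U)$. Otherwise $U$ is a *factor*. In that case we let $K_U$ be the kernel of the action of $N_U$ on $\partial\mathcal CU$, and set $Q_U=N_U/K_U$ and $D_U=Z_G(K_U)$. In both cases $\Lambda_U$ is the set of lines in $\{U\}^+$.

**Proposition 1.4.**

(i) *If $U$ is a line, then $\mathfrak S_U=\{U\}$.*

(ii) *Let $U$ be a factor. Then $K_U$ has uniformly bounded displacement on $F_U$, fixes every member of $\mathfrak S_U$, and acts geometrically on $E_U$. Its commensurator is $N_U$. The group $Q_U$ acts geometrically on $K_U\backslash F_U$ and has no nontrivial finite normal subgroup.*

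(iii) *For a factor $U$, there is a section $s:Q_U\to N_U$ whose values induce finitely many automorphisms of $K_U$, and such that words of bounded length in these values represent only finitely many elements of $K_U$. The image of $D_U$ in $Q_U$ has finite index.*

(iv) *For canonical $U$, the group $D_U$ fixes $U$ and every member of $U^\perp$, and lies in $K_W$ for every factor $W\perp U$. If $U\sqsubseteq W$ and $W$ is a factor, then $D_U<N_W$.*

(v) *Let $A_\sigma$ be the kernel of the map from $N_{\sigma^+}$ to the product of the $Q_W$, over the factors $W\in\sigma^+$. It acts geometrically on the product of the lines in $\sigma^+$. It has a finite index free abelian subgroup that is central in a finite index subgroup of $N_\sigma$. Every $D_U$ is f.g.*

*Proof:* (i) An end-preserving isometry of a quasi-line that moves one point boundedly moves all points boundedly. By lemma 1.2 and coboundedness, $F_U\to\mathcal CU$ is proper. So $U$ has no proper subdomains.

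(ii) Since $N_U$ is cobounded and $\partial\mathcal CU$ is infinite, $K_U$ consists of the elements with bounded displacement on $\mathcal CU$, and the bound is uniform. Lemma 1.2 and normality bound its displacement on $F_U$.

For $V\sqsubseteq U$ there are pairs of points that differ only in $\mathfrak S_V$ and have arbitrarily large $d_V$. So an element with bounded displacement sends $V$ into $\mathfrak S_V$, and therefore fixes it.

The space $F_U$ has bounded geometry. Hence the elements that move a base point by at most $r$ fall into finitely many sets, within each of which the images of two given distant points of $\mathcal CU$ agree up to a fixed constant. By weak acylindricity, these elements lie in finitely many cosets of $K_U$. Thus $Q_U$ acts properly, and $K_U$ is cobounded on $E_U$.

The eyries of $K_U$ are now the maximal elements of $U^\perp$, so its commensurator fixes $U$. The preimage of a finite normal subgroup of $Q_U$ has bounded displacement on $\mathcal CU$, so it is $K_U$.

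(iii) Choose $s(q)$ to move a base point of $E_U$ a bounded distance. Both finiteness claims follow because $K_U$ is f.g. and acts properly on $E_U$. In particular $Q_U\to Out(K_U)$ has finite image. Its kernel is the image of $D_U$.

(iv) An element of $D_U$ commutes with a group that is cobounded on $E_U$ (on $P_U$, if $U$ is a line). So it has bounded displacement there, and we argue as in (ii). If $U\sqsubseteq W$, then $K_W<N_U$, and $K_W<K_U$ when $U$ is a factor. Hence $D_U<VC(K_W)<N_W$.

(v) The first claim follows from (ii). The group $A_\sigma$ has polynomial growth, so it is virtually abelian by (c). Signed translation lengths embed a finite index subgroup as a lattice in some $\mathbb R^n$, on which $N_\sigma$ acts by signed permutations. Finally, $A_U$ contains $D_U$ if $U$ is a line, and contains $D_U\cap K_U$ if $U$ is a factor. ∎

Let $U$ be a factor. A domain $V\sqsubseteq U$ is *top* if $\hat V=U$, and *lower* otherwise. A top domain is orthogonal to no member of $\mathfrak S_U$.

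For canonical $W\sqsubset U$, the *region* $R_W$ is the projection of $P_W\cap P_U$ to $F_U$. Let $H_W<Q_U$ be the stabilizer of its support, $supp(W)\cap\mathfrak S_U$. By local finiteness, $H_W$ acts geometrically on $R_W$, and there are finitely many orbits of regions.

Let $Y_U$ be the Cayley graph of $Q_U$ with respect to a finite generating set together with representatives of the groups $H_W$. The *big domains* of $q\in Q_U$ are those big domains of a lift that lie in $\mathfrak S_U$.

**Proposition 1.5.** *Let $U$ be a factor.*

(i) *$Q_U$ is semihyperbolic and has finitely many conjugacy classes of finite subgroups. Its torsion subgroups are finite.*

(ii) *There is $\tau_1>0$ such that every element of infinite order in $Q_U$ has translation length at least $\tau_1$ on some big domain.*

(iii) *$Y_U$ is hyperbolic and satisfies the distance formula over the top domains. $Q_U$ acts on it acylindrically and non-elementarily. An element is loxodromic exactly when it has a top big domain.*

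*Proof:* (i) Apply (d) to $F_U$, and pass to the uniformly bounded $K_U$-orbits with the Hausdorff metric. By (c), the preimage in $D_U$ of a f.g. torsion subgroup is virtually abelian. So torsion subgroups are locally finite, and hence finite.

(ii) A bounded power of the element lifts to some $z\in D_U$ that centralizes a lattice in $A_U$. By Dirichlet's principle, there are a bounded $j\geq1$ and an element $a$ of this lattice such that $z^ja$ translates less than $\tau_0$ on every line of $\Lambda_U$. Its other big domains lie in $\mathfrak S_U$. Apply (c).

(iii) $Y_U$ is quasi-isometric to $F_U$ factored along the lower domains. This is an HHS whose unbounded domains are the top ones ([BHS3], proposition 2.4). No two of them are orthogonal, so it is hyperbolic ([BHS4], corollary 2.16). An element with a lower big domain virtually preserves a region, which gives the last claim. The group $Q_U$ is not virtually cyclic, because $\mathcal CU$ is not a quasi-line.

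Suppose that $d_Y(y_n,z_n)\to\infty$, and that unboundedly many elements move both points by at most $\epsilon$. Pass to a subsequence, and choose top domains $V_n$ of the largest possible height with $d_{V_n}(y_n,z_n)\to\infty$. By passing up, our elements send $V_n$ to boundedly many domains. Taking quotients of pairs, unboundedly many elements fix $V_n$ and move the two projections a bounded amount.

By weak acylindricity, unboundedly many elements of $Q_U$ have lifts that move all of $\mathcal CV_n$ by at most $2r_0$. Since $V_n$ is top, lemma 1.2 shows that they move a point of $F_U$ boundedly. This contradicts properness. ∎

Let $\mathcal D$ consist of the groups $D_U$ for factors $U$, and the groups $VC(N_\sigma)$ for nonempty orthogonal sets $\sigma$ of lines.

**Proposition 1.6.**

(i) *$Aut(G)$ permutes the groups $K_U$, and it preserves $\mathcal D$.*

(ii) *For $H<G$, only finitely many members of $\mathcal D$ have finite orbits under conjugation by both $H$ and $VC(H)$.*

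(iii) *For a factor $U$, the members of $\mathcal D$ contained in $N_U$ form finitely many $N_U$-conjugacy classes.*

*Proof:* (i) Let $\alpha\in Aut(G)$, let $U$ be a factor, and let $\sigma$ consist of the closures of the eyries of $\alpha(D_U)$. This group contains $F_2$ and lies virtually in $N_{\sigma^+}$. By propositions 1.4(v) and 1.5, it virtually acts non-elementarily on $Y_{U'}$ for some factor $U'\in\sigma$. Its centralizer virtually fixes $U'$ and has finite image in $Q_{U'}$. So $\alpha(K_U)$ lies virtually in $K_{U'}$.

Consequently $J=\alpha^{-1}(D_{U'})$ lies in $VC(K_U)<N_U$, and it is normalized by a finite index subgroup of $D_U$. It contains $F_2$, while $J\cap K_U$ has finite conjugacy classes. So its image in $Q_U$ is infinite, and therefore acts non-elementarily on $Y_U$ ([Os], lemma 7.1). As before, $\alpha^{-1}(K_{U'})$ lies virtually in $K_U$.

Thus $\alpha(K_U)$ and $K_{U'}$ are commensurable. By proposition 1.4(ii), they are equal.

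Call an element of infinite order a *multitwist* if its big domains form a set $\sigma$ of lines. For a multitwist $g$, the groups $VC(\langle g\rangle)$ and $N_\sigma$ are commensurable, by proposition 1.4(v). For every nonempty orthogonal set $\sigma$ of lines, $N_\sigma$ arises in this way from a generic element of $A_\sigma$. So it remains to characterize multitwists algebraically.

We claim that $g$ fails to be a multitwist exactly when the following holds for some factor $U$:

> A power of $g$ has an image $q\in Q_U$ of infinite order, and every $h\in N_U$ that maps to a nontrivial power of $q$ has centralizer virtually contained in $N_U$, with virtually cyclic image.

If $g$ has a big domain whose closure $U$ is a factor, this follows from proposition 1.5(iii).

Conversely, suppose that it holds for a multitwist, and let $V\sqsubset U$ be a big line of $g$. The group $D_V<N_U$ centralizes a power of $g$ and has infinite image. So some $h\in D_V$ maps to a nontrivial power of $q$. Then $N_V$ lies virtually in $N_U$, with virtually cyclic image, and hence $V^\perp\subset supp(U)$. Since $V^\perp\neq U^\perp$, some $W\sqsubseteq U$ is orthogonal to $V$. But a virtually cyclic group cannot project coarsely onto $\mathcal CV\times\mathcal CW$.

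(ii) Let $W_i$ be the eyries of $H$, and let $U_j$ be the maximal elements of their common orthogonal complement. The group $H$ virtually fixes each $U_j$, and lies virtually in $K_{U_j}$ when $U_j$ is a factor. So $D_{U_j}<VC(H)$.

If a canonical $U$ has finite orbits under both groups, then all the $W_i$ and $U_j$ lie in $supp(U)$. They form a maximal orthogonal family, so a fixed point of their common product region lies uniformly close to $P_U$. By local finiteness, there are finitely many such $U$. The domains that define a member of $\mathcal D$ are among its eyries, and (ii) follows.

(iii) The domains that define such a member lie in $supp(U)$, so their common product region meets $P_U$. Apply local finiteness. ∎

## §2. Limits of automorphisms and their diagrams

Fix a finite family $\mathcal F$ of f.g. subgroups, possibly empty. Let $Aut_{\mathcal F}(G)$ be the group of automorphisms that restrict to a conjugation on each of them.

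We write ${}^*$ for ultrapowers over a nonprincipal ultrafilter on $\mathbb N$, and use transfer and countable saturation. A subgroup of ${}^*G$ is *standard* if it has the form ${}^*H$.

A countable group that is not f.g. is a strictly increasing union of f.g. subgroups. Its ultrapower then has an element outside ${}^*\Delta$ for every f.g. $\Delta$. So our goal is to show that every $\alpha\in{}^*Aut_{\mathcal F}(G)$ lies in ${}^*\Delta$ for some f.g. $\Delta<Aut_{\mathcal F}(G)$. We call such an $\alpha$ *tame*. Tame automorphisms form a group, which contains the standard and the inner ones.

Let $\mathbb M={}^*G/G$, so that points at finite distance are identified. The group $G$ acts on $\mathbb M$ through $\alpha$. Domains are now taken from ${}^*\mathfrak S$.

Identifying points at finite distance turns $\mathcal CV$ into a tree $T_V$ over the ordered group ${}^*\mathbb R/\{\text{finite numbers}\}$. A point $x\in\mathbb M$ is determined by its coordinates $x_V\in T_V$. We say that $V$ *separates* $x$ and $y$ if $x_V\ne y_V$.

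Product regions become exact products:
$$P_W=\{x:\ x_V=\rho^W_V\text{ for all }V\notin supp(W)\}.$$
The *gate* of $x$ in $P_W$ is the point that agrees with $x$ on $supp(W)$. Consistency and bounded geodesic image give the following.

(∗) If $V\notin supp(W)$, and $x_V,y_V$ lie in the same direction at $\rho^W_V$, then $d_W(x,y)$ is bounded by a fixed standard constant, for all representatives of $x$ and $y$. If $V\pitchfork W$, every point $x$ has $x_V=\rho^W_V$ or $x_W=\rho^V_W$.

**Definition 2.1.** *A canonical domain $W$ is* anchored *if $\alpha^{-1}(D_W)$ is standard. A* move *with label $W$ is a pair of points of $P_W$ that differ only in $\mathfrak S_W$, where $W$ is anchored. A* chain *is a finite sequence of consecutive moves. The* level *of a line is $0$, and the level of a factor is its height plus one.*

There are countably many anchored domains, and $G$ permutes them.

**Lemma 2.2.**

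(i) *For $H<G$, the closures of the eyries of $\alpha({}^*H)$ are anchored.*

(ii) *Let $W,W'$ be anchored. The maximal elements $W_j$ of $supp(W)\cap supp(W')$ are anchored and pairwise orthogonal. The gate of $P_{W'}$ in $P_W$ lies in every $P_{W_j}$.*

(iii) *The gate in $P_W$ of a $W'$-move is a chain whose labels are among those $W_j$ that are nested in $W'$.*

*Proof:* Both $\alpha({}^*H)$ and $\alpha({}^*VC(H))$ permute the eyries. So (i) follows from proposition 1.6.

The common support is a union of four mutually orthogonal closed sets. By lemma 1.3, the $W_j$ are the eyries of $N_W\cap N_{W'}$. This group has finite index in the intersection of the normalizers of $D_W$ and $D_{W'}$, so (i) applies.

If $V\notin supp(W_j)$, then $V$ lies outside the common support. On the gate, its coordinate is $\rho^W_V$ or $\rho^{W'}_V$, and this equals $\rho_V^{W_j}$. This proves (ii), and (iii) follows. ∎

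Taking $W'=W$, the maximal elements of $W^\perp$ are anchored. By proposition 1.4(iv), an element of $D_W$ displaces a point of $P_W$ by a chain with labels in $\{W\}\cup\Lambda_W$.

Let $W$ be anchored. Two points lie in the same *$W$-block* if their projections to $F_W$ are joined by a chain with labels properly nested in $W$. Lemma 2.2 gives:

(B1) A move with label $W'$ preserves the $W$-block, unless $W\sqsubseteq W'$.

(B2) If $W'$ is anchored and transverse to $W$, then $P_{W'}$ lies in a single $W$-block.

**Definition 2.3.** *A* diagram *for $\alpha$ is a connected graph $X$ with a free cofinite $G$-action, together with an equivariant map $v\mapsto x_v$ from its vertices to $\mathbb M$, such that:*

(1) *each edge is either labeled, equivariantly, and maps to a move with that label, or is unlabeled and maps to a point;*

(2) *each member of $\mathcal F$ preserves a nonempty connected subgraph with no labeled edges.*

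Diagrams exist. Each member of $\mathcal F$ fixes a point of $\mathbb M$. Moreover, $\mathbb M$ is the product of the spaces $F_W$ over the maximal domains $W$, and these are anchored by lemma 2.2(i).

We shall simplify a diagram gradually. We begin with the terminal case.

## §3. Finite generation I: diagrams labeled by lines

**Proposition 3.1.** *If $\alpha$ has a diagram in which every label is a line, then $\alpha$ is tame.*

*Proof:* Let $\mathbb M_0$ be the set of points joined to the diagram by chains labeled by lines. Suppose that $y\in\mathbb M_0$ lies in $P_V$ for all $V$ in an orthogonal set $\sigma$ of anchored lines, possibly empty. We call the orbit $A$ of $y$ under $\langle D_V:V\in\sigma\rangle$ a *flat*. That group is $\alpha({}^*G_A)$ for a f.g. virtually abelian group $G_A<G$.

The coordinates that vary on $A$ are those in $\bigcup_{V\in\sigma}\Lambda_V$, and $D_{V'}<D_V$ whenever $V'\in\Lambda_V$. Hence the intersection of the groups of finitely many flats acts transitively on the intersection of these flats.

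Cover $\mathbb M_0$ by flats, indexing the translates of each $A$ by $G/G_A$. Let $\mathcal N$ be the nerve of this cover. We use ordered simplices, with repetitions allowed.

We claim that $\mathcal N$ is simply connected. By the nerve lemma, it suffices to contract each closed chain across flats. Delete the trivial moves, so that every label occurs at least twice. Take two closest moves with the same label $V$. A label between them occurs there only once, so it separates two points of $P_V$, and is orthogonal to $V$. The two $V$-moves can therefore be brought together across squares in flats, and merged. This shortens the chain, and proves the claim.

Choose a connected cofinite subgraph $\Gamma\subset\mathcal N$. By condition (2) of definition 2.3, we may assume that each member of $\mathcal F$ preserves a connected subgraph of $\Gamma$ with trivial vertex stabilizers. Since $G$ is f.p. and stabilizers are f.g., finitely many orbits of loops normally generate $\pi_1\Gamma$. So $\pi_1\Gamma$ dies in some cofinite 2-complex $\Sigma$ with $\Gamma\subset\Sigma\subset\mathcal N$.

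Consider the category whose objects are orbit representatives of the simplices of $\Sigma$. A morphism $\kappa\to\lambda$ is a face operator $d$ together with an element $g\in G$ such that $d(g\kappa)=\lambda$. For fixed $\kappa$, $\lambda$ and $d$, these elements form a coset $G_\lambda g$ or the empty set.

The fundamental group of this category is that of the quotient complex of groups, an extension of $G$ by $\pi_1\Sigma$ ([BH], III.$\mathcal C$). The subcategory given by $\Gamma$ has image $G$ in it.

Let $\mathcal A$ be the group of automorphisms of the category that fix objects and face operators. We obtain a homomorphism $\mathcal A\to Aut(G)$. Its image lies in $Aut_{\mathcal F}(G)$, because morphisms to objects with trivial stabilizer are fixed.

The group $\mathcal A$ is f.g. To see this, choose $n$ such that the subgroups $G_\lambda^n$ generated by $n$-th powers are free abelian. The morphisms form finitely many cosets of these lattices, and composition is affine on each composable pair of cosets. The finite index subgroup of $\mathcal A$ that preserves every coset is exactly the group of integral affine automorphisms of the cosets that commute with composition. It is arithmetic, and hence f.g. [BHC].

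For each object $\kappa$, choose $y_\kappa\in{}^*G$ representing a point in the intersection of its flats. Put
$$\Phi(d,g)=y_\lambda^{-1}\alpha(g)y_\kappa .$$
By local finiteness, $\Phi({}^*G_\lambda)$ is a standard subgroup. By the transitivity noted above, each $\Phi({}^*G_\lambda g)$ contains a standard element, so it is a standard coset.

By transfer, some $\alpha_0\in Aut(G)$ and some elements $y^0_\kappa\in G$ define a map $\Phi_0$ with the same finitely many images. Then $\Phi_0^{-1}\Phi$ lies in ${}^*\mathcal A$, and it induces $\alpha_0^{-1}\alpha$ up to an inner automorphism. It follows that $\alpha_0\in Aut_{\mathcal F}(G)$ and that $\alpha$ is tame. ∎

## §4. Finite generation II: twisting along a factor

We now suppose that the maximal level of a label in a diagram $X$ is $k\ge1$, and fix a label $U$ of that level. In this section we construct the automorphisms that will remove its $G$-orbit $\mathcal U$ from the diagram.

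After conjugating $\alpha$, we may assume that $U\in\mathfrak S$. Let $N,K,D<G$ be the subgroups whose ultrapowers $\alpha$ carries onto those of $N_U,K_U,D_U$. They are the corresponding groups of some factor. Put $Q=N/K$.

The automorphism $\alpha$ induces an isomorphism $\beta:{}^*Q\to{}^*Q_U$. Through it, $Q$ acts on $\mathbb F={}^*Q_U/Q_U$, which is the first factor of $P_U\subset\mathbb M$.

A canonical $W\sqsubset U$ is anchored if and only if $\beta^{-1}(H_W)$ is standard. Indeed, $H_W$ is the commensurator of the image of the normalizer of $D_W$ in $N_U$, which gives one implication. Lemma 2.2(i) gives the other. In this case we also call the region $R_W\subset\mathbb F$ anchored.

A *class* is a maximal subset of $\mathbb F$ whose points are joined by finite sequences of intersecting anchored regions. Thus the $U$-blocks are the preimages of the classes.

Let $X_U$ be the set of endpoints of the $U$-edges. It is a free cofinite $N$-set. A *cocycle* is a map $\delta:X_U\times X_U\to D$ satisfying
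$$\delta(u,v)\delta(v,w)=\delta(u,w),\qquad \delta(nv,nw)=n\delta(v,w)n^{-1}.$$
Give a translate $g(v,w)$ of a $U$-edge the value $g\delta(v,w)g^{-1}$, and give all other edges the value $1$. For a path $\gamma$ in $X$, let $\delta(\gamma)$ be the ordered product of these values.

**Lemma 4.1.** *There is a finite set of pairs in $X_U$, each lying in a single $U$-block, such that every cocycle that is trivial on these pairs satisfies:*

(i) *$\delta(\gamma)=1$ for every closed path $\gamma$;*

(ii) *$\delta(\gamma)=\delta(v,zv)$ for every path from $v\in X_U$ to $zv$, where $z\in D$;*

(iii) *$\delta(\gamma)=1$ for every path from $v$ to $gv$, where $v$ lies on an edge with label $W\notin\mathcal U$, and $g\in G$ satisfies $\alpha(g)\in D_W$.*

*Proof:* Since $G$ is f.p. and the groups involved are f.g., it suffices to treat finitely many paths. Write a path as a word whose letters are its edges with labels in $\mathcal U$. In case (ii), append the $U$-letter $(zv,v)$.

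By (B1), (B2) and the remark after lemma 2.2, the word has two properties. First, for every $U'\in\mathcal U$, the $U'$-letters trace a closed path in the set of $U'$-blocks. Second, at a $U'$-letter, the current $U''$-block is that of $P_{U'}$, for every $U''\in\mathcal U$ transverse to $U'$.

Both properties survive three operations: deleting a letter whose ends lie in one block, merging adjacent letters with the same label, and interchanging adjacent letters with orthogonal labels. The last operation preserves the value of the word, by proposition 1.4(iv). Each of the other two preserves the value provided $\delta$ is trivial on one specified pair that lies in a single block.

These operations reduce the word to the empty word. Indeed, after all possible deletions, every label occurs at least twice. Take two closest letters with the same label $U'$. A label between them occurs there once and changes its own block, so it is not transverse to $U'$. Hence it is orthogonal to $U'$, and the two letters can be merged.

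Only finitely many pairs are used, and they do not depend on $\delta$. ∎

We next build a graph $\Theta$ with a free cofinite $Q$-action, and an equivariant map $v\mapsto y_v$ from its vertices to $\mathbb F$. Start with the vertex set $K\backslash X_U$, and make the following additions equivariantly.

1. Join each pair from lemma 4.1 by a path. Each of its edges $e$ either maps to a point, or is assigned an anchored region $R_e$ that contains the images of its ends.
2. For each ${}^*Q$-orbit of regions, add an edge assigned to an anchored region in that orbit. One exists by proposition 1.6(iii).
3. Write the stabilizer of $R_e$ as $\beta({}^*H_e)$. For an endpoint $v$ of $e$ and each of finitely many generators $h$ of $H_e$, add an edge $(v,hv)$ assigned to $R_e$.

Thus $H_e$ preserves the component containing $e$. Let $\mathcal H$ be the family of stabilizers of components of $\Theta$. It consists of finitely many conjugacy classes of f.g. subgroups.

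Let $M$ be the group of bijections $v\mapsto p(v)v$ of the vertices of $\Theta$, where $p$ takes values in $Q$, is constant on components, and satisfies
$$p(qv)=\varphi(q)p(v)q^{-1}$$
for some $\varphi\in Aut(Q)$. It maps onto the group of automorphisms that restrict to a conjugation on every member of $\mathcal H$. The kernel is a finite product of centralizers of members of $\mathcal H$, so it is f.g.

An element of ${}^*M$ *twists* the data $(\beta,y_v)$ to $(\beta\varphi,\beta(p(v))y_v)$.

Define $\widetilde M$ in the same way, with $p$ taking values in $D$, and with $\varphi$ an automorphism of $N$ that is the identity on $K$. It acts on $X_U$ by $v\mapsto p(v)v$.

**Lemma 4.2.** *The image of $\widetilde M$ in $M$ has finite index.*

*Proof:* Fix a finite presentation of $Q$, with generators $a$. Fix vertices $v_i$ in representatives of the orbits of components, and finitely many words $b$ that generate the stabilizer of each of these components. Let $s$ be the section from proposition 1.4(iii).

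For $m=(\varphi,p)\in M$, put $\tilde a=s(\varphi(a))$ and $\tilde p_i=s(p(v_i))$. Record the automorphisms of $K$ induced by these elements, the values of the relators on the $\tilde a$, and the elements
$$\tilde p_i^{-1}\,b(\tilde a)\,\tilde p_i\,s(b)^{-1}\in K.$$
By proposition 1.4(iii), there are finitely many possible records.

Suppose that $m$ and $m'$ have the same record. Then $\tilde a\mapsto\tilde a'$ extends the identity of $K$ to an automorphism of $N$. On the $N$-stabilizer of the component of $p(v_i)v_i$, this automorphism is conjugation by $\tilde p_i'\tilde p_i^{-1}\in D$. Hence $m'm^{-1}$ lifts to $\widetilde M$. ∎

**Proposition 4.3.** *Each $m=(\varphi,p)\in\widetilde M$ determines some $\tau_m\in Aut_{\mathcal F}(G)$, with the following properties.*

(i) *$m\mapsto[\tau_m]$ is a homomorphism to $Out(G)$. The automorphism $\tau_m$ preserves $N$ and $K$, and it induces the same automorphism of $Q$ as $\varphi$.*

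(ii) *Suppose that $m\in{}^*\widetilde M$, and that after twisting by $m$ all the points $y_v$ lie in one class. Then $\alpha\tau_m$ has a diagram with labels of level at most $k$, and with fewer orbits of labels of level $k$.*

*Proof:* The cocycle $\delta_m(v,w)=p(v)^{-1}p(w)$ satisfies lemma 4.1. So there is a function $\pi$ from the vertices of $X$ to $G$ such that $\pi(v)^{-1}\pi(w)$ is the value of any path from $v$ to $w$. Normalize it to agree with $p$ at one vertex of $X_U$.

The map $f_m(v)=\pi(v)v$ is equivariant with respect to the endomorphism
$$\tau_m(g)=\pi(gv)\,g\,\pi(v)^{-1},$$
which does not depend on $v$. This endomorphism restricts to a conjugation on each member of $\mathcal F$.

Let $(v,w)$ be a $U$-edge, and put $z=\delta_{m'}(v,w)$. The composition $f_mf_{m'}$ gives this edge the value $\pi(v)^{-1}\pi(zw)z$. By lemma 4.1(ii), this equals $\delta_m(v,zw)z=\delta_{mm'}(v,w)$. Edges without a label in $\mathcal U$ still get the value $1$. So $f_mf_{m'}$ and $f_{mm'}$ differ by a left translation. Hence the $\tau_m$ are automorphisms, and we obtain the homomorphism in (i).

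By lemma 4.1(ii), for every $v\in X_U$, the restriction of $\tau_m$ to $D$ is $\varphi$ followed by conjugation by $\pi(v)p(v)^{-1}$. Our normalization gives $\tau_m|_D=\varphi|_D$. The normalizer of $D$ is $N$, and its centralizer is $K$. So $\tau_m$ preserves both groups, and $\pi(v)\in Kp(v)$ on $X_U$. Finite index subgroups of $Q$ have trivial centralizer, which completes (i).

For (ii), map each vertex $v$ to $\alpha(\pi(v))x_v$. This map is equivariant for $\alpha\tau_m$, and unlabeled edges still map to points.

An edge at $v$ with label $W\notin\mathcal U$ becomes a move along $\alpha(\pi(v))W$. By lemma 4.1(iii), the group of this domain pulls back to the same subgroup of $G$ as before. So it is anchored, and factors that were in one orbit remain in one orbit.

The ends of a $U$-edge remain in $P_U$. They differ only in $\mathfrak S_U\cup\Lambda_U$, and their projections to $\mathbb F$ are the twisted points $y_v$. By assumption, they are joined by a chain with labels of level less than $k$. Subdivide the edge and its translates accordingly. ∎

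## §5. Finite generation III: JSJ decompositions of factors and the general case

We keep the notation of the previous section. It remains to find the required twist.

**Theorem 5.1.** *There are a f.g. subgroup $M_1<M$ and an element $m\in{}^*M_1$ such that, after twisting by $m$, all the points $y_v$ lie in one class.*

Twisting by a standard element of $M$ changes neither the set of points $y_v$ nor the anchored regions. By lemma 4.2 and proposition 4.3, every twist of $\beta$ comes from an element of ${}^*Aut(G)$, up to such a standard twist. So lemma 2.2, and the lemmas below, remain valid after any twisting.

**Lemma 5.2.** *For $H\in\mathcal H$, the group $\beta({}^*H)$ is conjugate to a standard subgroup of ${}^*Q_U$.*

*Proof:* Consider a component with stabilizer $H$, and lift a maximal tree of its quotient by $H$, with root $v_0$. The group $\beta({}^*H_e)$ is transitive on $R_e$. So we can choose $g_v\in{}^*H$ with $y_v=\beta(g_v)y_{v_0}$, where $g_{v_0}=1$ and $g_w\in{}^*H_e\,g_v$ along each edge $e=(v,w)$ of the tree. Here $H_e=1$ if $e$ has no region.

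For each remaining edge $e=(v,tw)$, choose $h\in{}^*H_e$ such that $g_v^{-1}htg_w$ fixes $y_{v_0}$.

These finitely many elements, together with the groups $g_v^{-1}\,{}^*H_e\,g_v$, internally generate ${}^*H$. Indeed, they generate each $g_v$ by induction along the tree, and then each $t$.

Apply $\beta$, and conjugate by a representative of $y_{v_0}$. The elements become standard. The groups become stabilizers of regions through the base point, and these are standard by local finiteness. ∎

For the rest of the proof of theorem 5.1, all domains lie in $\mathfrak S_U$. A domain is *bound* if it lies in the support of an anchored region, or equivalently, if it is nested in an anchored $W\sqsubset U$. Otherwise it is *free*.

A free domain is constant on every class. By lemma 2.2(ii), a bound domain is nonconstant on exactly one class, and we say that it *belongs* to that class.

**Lemma 5.3.** *Domains that belong to different classes are transverse.*

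*Proof:* Nested bound domains belong to the same class. Suppose that $V\perp V'$, with $V\sqsubseteq W$ and $V'\sqsubseteq W'$ for anchored $W,W'\sqsubset U$.

The closures of $V$ and $V'$ are orthogonal. By proposition 1.4(iv), $D_{\hat V}$ and $D_{\hat V'}$ supply commuting elements of infinite order in $H_W$ and $H_{W'}$. By transfer, there are such elements of the form $\beta(c),\beta(c')$ with $c,c'\in Q$.

Their big domains are equal or orthogonal, and lie in $supp(W)$ and $supp(W')$ respectively. The closures of these domains are anchored, and their regions connect $R_W$ to $R_{W'}$. ∎

Given $z\in\mathbb F$ and a set $\mathcal V$ of domains, a *shadow* is the set of points whose $V$-coordinate lies in a given direction at $z_V$, for some $V\in\mathcal V$.

**Lemma 5.4.** *Let $b,b'$ lie in a class $B$. If no shadow containing $b$ meets a shadow containing $b'$, then some point of $B$ agrees with $z$ on $\mathcal V$.*

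*Proof:* Suppose not. Then $b$ lies in a shadow, so $b\ne b'$. Taking the gate of $z$ shows that each anchored region in $B$ lies in a shadow defined by a domain outside its support.

Choose a shortest sequence $R_1,\dots,R_n$ of consecutively intersecting anchored regions from $b$ to $b'$. Subject to this, maximize the last index $i$ for which $R_i$ lies in a shadow containing $b$. Then $1\le i<n$.

Let $V\in\mathcal V$ be constant on $R_{i+1}$, with value different from $z_V$. The corresponding shadow omits $b$, by maximality. It omits $b'$, because it meets $R_i$. So $V$ is nonconstant on a region before $R_{i+1}$ and on a region after it.

By lemma 2.2(ii), these two regions meet an anchored region $R$ whose support contains their entire common support. Since $n$ is minimal, they are $R_i$ and $R_{i+2}$.

Replace $R_{i+1}$ by $R$, and repeat the argument. We obtain a domain that is constant on $R$ and lies in the common support of $R_i$ and $R_{i+2}$. This is a contradiction. ∎

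**Lemma 5.5.** *A finite subgroup $E<Q$ that preserves a class $B$ fixes a point of $B$.*

*Proof:* Choose a finite connected $E$-invariant graph $\Gamma$ of moves in $B$. Minimize the maximal level $l$ of its labels, and then the number of labels of that level. If there are no labels, we are done. Otherwise let $\mathcal W$ be an $E$-orbit of labels of level $l$.

If $\mathcal W$ is pairwise orthogonal, the intersection of its regions is an invariant subset of $B$. The group $E$ fixes a point of $\mathbb F$, by proposition 1.5(i), and the gate of this point in the intersection is as required. So suppose that $\mathcal W$ contains a transverse pair.

For $W_1\pitchfork W_2$ in $\mathcal W$, every vertex of $\Gamma$ lies in the $W_1$-block of $R_{W_2}$ or in the $W_2$-block of $R_{W_1}$. To see this, follow a path from the vertex to the first edge with either label.

Choose such a pair to maximize the number of $W\in\mathcal W$ that are transverse to $W_1$ and have $R_W$ in the $W_1$-block of $R_{W_2}$. Suppose that some $W_3\in\mathcal W$ transverse to $W_1$ has its region in another block. Each counted $W$ is then transverse to $W_3$, and by the previous paragraph it is counted for $(W_3,W_1)$. So is $W_1$, which contradicts maximality.

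By transitivity, every $W\in\mathcal W$ therefore has a *main* block, which contains the regions of all members of $\mathcal W$ transverse to it. The main block contains a vertex $u_W$ of $\Gamma$ that lies in $R_W$.

We use the following consequence of lemma 2.2(iii). Suppose that $u\in R_W$ is joined to $y$ by a chain. Let $y'\in R_W$ agree with $u$ on $\mathfrak S_W$ and with $y$ on $W^\perp$. Then $u$ is joined to $y'$ by a chain whose labels are orthogonal to $W$ and nested in the old labels.

Start with a vertex $y$ of $\Gamma$. For each $W\in\mathcal W$ in turn, replace $y$ by this point $y'$, with $u=u_W$. This places $y$ in the main block of $W$, and does not remove it from any other main block. In the end, all of $Ey$ lies in all the main blocks, and it is connected by chains with no new labels of level $l$.

In such a chain, the portion from the first $W$-move to the last has both ends in $R_W$ and in the same $W$-block. By the same consequence of lemma 2.2(iii), it can be replaced by moves orthogonal to $W$, followed by moves of lower level. We can thus remove every label in $\mathcal W$, which contradicts the choice of $\Gamma$. ∎

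A *galaxy* is a maximal subset of $\mathbb F$ whose points are at finite $Y_U$-distance from one another. Every class lies in a galaxy.

If a lower domain $V$ separates $y$ and $z$, then the $Y_U$-distance from $y$ to $P_V$ is bounded by a standard function of $d_Y(y,z)$. Indeed, consistency and bounded geodesic image give $d_S(y,\rho^V_S)\le d_S(y,z)+O(1)$ for every top $S$. We call this the *location estimate*.

**Proposition 5.6.** *Let $L<Q$ be f.g. and preserve a galaxy $\Omega$. Let $H_1,\dots,H_r<L$ be infinite subgroups, each preserving a class in $\Omega$. Suppose that $L$ does not split over a finite group relative to them. Then at most one class in $\Omega$ has infinite stabilizer in $L$.*

*Proof:* Call these classes *large*. Take finitely many points in large classes, including one in a class preserved by each $H_i$. Map a connected graph with a free cofinite $L$-action equivariantly onto their orbits.

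*Every proper nonempty set of vertices that is a union of preimages of classes has infinite boundary.* Otherwise, cone off these preimages. A finite edge cut then separates two cone points. The structure tree theorem ([DD], II.2.20) gives an $L$-tree with finite edge stabilizers in which the cone points have fixed vertices, two of them distinct. This is a nontrivial splitting relative to the $H_i$.

We apply this principle three times, including any needed points in the graph.

*(1) No free domain separates two large classes.* Otherwise choose such a domain $V$ of maximal height. It is lower, since the classes lie in one galaxy.

The ends of an edge are separated by only finitely many $L$-translates of $V$. If not, passing up gives free domains of greater height with arbitrarily large projections. Being free is a countable conjunction of internal conditions, so saturation gives one with infinite projection, contrary to the choice of $V$.

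Thus the edges separated by $V$ form finitely many orbits under $Stab_L(V)$. By our principle, each of two distinct values $t,t'\in T_V$ has an infinite stabilizer in this group. Choose elements $c,c'$ of infinite order in these stabilizers.

An element of $Stab_L(V)$ has no big domain equal or orthogonal to $V$, since $V$ would then be bound, by lemma 2.2(i). So the domain $W$ given by proposition 1.5(ii) for $c$ is properly nested in $V$. By (∗), $c$ fixes no point of $T_V$ other than $\rho^W_V$. Hence $c$ fixes only $t$, and similarly $c'$ fixes only $t'$. Then $cc'$ is hyperbolic on $T_V$, so $V$ is one of its big domains. This is a contradiction.

By (1) and saturation, the domains that separate two points of large classes lie in the supports of finitely many anchored regions. So they belong to finitely many classes. For any class $B$, the edges separated by its domains therefore form finitely many $Stab_L(B)$-orbits.

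*(2) If $B\ne B'$ are large and $b'\in B'$, then some point of $B$ agrees with $b'$ on all domains that belong to $B$.* Suppose not, and apply our principle to the vertices that agree with $b'$ on these domains. We obtain an element $c\in Stab_L(B)$ of infinite order such that all the points $c^nb'$ agree with $b'$ on them. Fix $b\in B$, and let $W$ be given by proposition 1.5(ii) for $c$.

Suppose first that $W$ is lower. Apply lemma 5.4 to $b$ and $c^nb$, with $z\in P_W$ and with $\mathcal V$ the complement of $supp(W)$. By (∗), its hypothesis holds for large standard $n$. So $B$ meets $P_W$, and therefore contains the anchored region $R_{\hat W}$.

If $V\notin supp(W)$ belongs to $B$, then $b'_V=\rho^W_V$. Otherwise (∗) would bound $d_W(b',c^nb')$. So the gate of $b'$ in $R_{\hat W}$ is the required point.

Now suppose that $W$ is top, so that $d_Y(b',c^nb')\to\infty$. Take $z=b'$, and let $\mathcal V$ consist of the domains that belong to $B$. Let $V$ and $V'$ define shadows containing $b$ and $c^nb$ respectively.

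By the location estimate, $P_V$ is near $b'$ and $P_{V'}$ is near $c^nb'$ in $Y_U$, with a bound independent of $V$, $V'$ and $n$. For large $n$, it follows that $V\pitchfork V'$, and that $V$ does not separate $P_{V'}$ from $c^nb'$. Hence $\rho^{V'}_V=b'_V$, and similarly $\rho^V_{V'}=b'_{V'}$. By (∗), the two shadows are disjoint. Lemma 5.4 now gives the required point.

*(3) Conclusion.* Say that a third class is *between* two large classes $B,B'$ if one of its domains separates them. Such a class lies in $\Omega$, by the location estimate, and is large, by our principle. Choose $B\ne B'$ with the fewest classes between them.

Suppose that $B_1$ is between $B$ and $B'$, as witnessed by $V_1$, and that $B_2$ is between $B$ and $B_1$, as witnessed by $V_2$. By lemma 5.3, $V_1\pitchfork V_2$. Moreover, $\rho^{V_1}_{V_2}$ is the $V_2$-coordinate of $B_1$, and $\rho^{V_2}_{V_1}$ is the $V_1$-coordinate of $B_2$.

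By (∗), $B$ and $B_2$ agree on $V_1$. So $B'$ and $B_2$ disagree on $V_1$, and hence $B'$ and $B_1$ agree on $V_2$. Thus $B_2$ is between $B$ and $B'$. The pair $B,B_1$ then contradicts minimality, so no class is between $B$ and $B'$.

Apply (2) to both $B$ and $B'$. The two resulting points agree on the domains that belong to $B$ or $B'$, on all other bound domains, and, by (1), on the free domains. So they are equal, which contradicts $B\neq B'$. ∎

*Proof of theorem 5.1:* We perform finitely many twists. Each lies over the ultrapower of a f.g. group of automorphisms of $Q$ that restrict to conjugations on the members of $\mathcal H$. Since $M\to Aut(Q)$ has f.g. kernel, this suffices.

We use a standard consequence of acylindricity. Suppose that the elements of $C<Q$ move two points at infinite $Y_U$-distance by infinitesimal fractions of that distance. Their commutators have uniformly bounded displacement on the middle of the segment, so there are boundedly many of them. An elliptic element of $C$ has bounded order, for the same reason. Hence $C$ is finite, or is virtually cyclic and contains a loxodromic element.

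In particular, suppose that an infinite $C$ preserves two galaxies. Then it does not reverse its axis, so it has a central loxodromic element $z$. Every $C$-invariant galaxy meets the axis, so ${}^*\langle z\rangle$ acts transitively on these galaxies.

*Step 1: splittings over finite groups.* By lemma 5.2, $\beta$ carries $\mathcal H$, up to conjugacy, to a standard family $\mathcal H'$. Consider the Stallings–Dunwoody deformation space of $Q$ relative to $\mathcal H$. Its reduced trees all have the same vertex stabilizers, and are connected by slide moves ([GL1], theorem 7.2). Let $M_0$ be the group of automorphisms of $Q$ that restrict to a conjugation on each vertex stabilizer.

Each vertex group is a coarse retract of $Q$, so it has finitely many conjugacy classes of finite subgroups. Hence there are finitely many ways to attach the edges, and $M_0$ has finitely many orbits of reduced trees.

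The stabilizer of a tree in $M_0$ is virtually generated by inner automorphisms and by twists by centralizers of edge groups in the adjacent vertex groups ([Le], §2). These centralizers are f.g., since they are vertex groups in splittings of f.g. centralizers over finite groups. Up to these twists, a tree admits finitely many slides. Thus $M_0$ acts cofinitely on a connected graph, with f.g. vertex stabilizers, and so it is f.g.

By transfer, the pairs $(Q,\mathcal H)$ and $(Q_U,\mathcal H')$ are isomorphic. After twisting by ${}^*M_0$, we may therefore assume that $\beta$ carries a standard reduced tree $S$ to a standard $Q_U$-tree.

For a vertex $a$ of $S$, let $\mathbb F_a\subset\mathbb F$ be the image of the corresponding coset of a vertex group. Each edge $e$ determines a point $o_e$, which is fixed by its stabilizer and lies in $\mathbb F_a$ for both of its endpoints $a$. Collapsing the branches at $a$ gives an equivariant retraction $r_a:\mathbb F\to\mathbb F_a$.

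By the construction of $\Theta$, the stabilizer of every region is elliptic. So $r_a$ is the identity on a region whose stabilizer fixes $a$, and is constant on every other region.

*Step 2: each infinite vertex group $L$ of $S$ can be made to preserve a galaxy.* The group $L$ is f.p., and is one-ended relative to the infinite members of $\mathcal H$ that it contains. Take a minimal JSJ tree $T$ over virtually cyclic groups, relative to these members.

We use the following facts from [GL2], §§2, 5 and 6. Flexible vertex groups are slender, or are QH with finite fiber. The QH groups and their boundary subgroups depend only on the JSJ deformation space. So do the commensurability classes of the edge groups, since minimal trees in this space map onto one another.

Consequently $\beta$ carries each of these objects to a conjugate of one of finitely many standard ones. The image of an edge group is either elliptic in $Y_U$, or has a fixed finite index in a conjugate of a standard maximal virtually cyclic group. In both cases it preserves a galaxy. So does a slender vertex group, which is elliptic, or commensurable with an edge group or with a member of $\mathcal H$.

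Let $L_v$ be a QH vertex group. Its automorphisms that restrict to conjugations on boundary subgroups and on finite subgroups form a f.g. group ([DG], theorem 8.1). This group has finite index in the group preserving the boundary structure. Its elements extend to $Q$, acting by conjugations on the other vertex groups and on the members of $\mathcal H$. After twisting by its ultrapower, $\beta|_{L_v}$ is conjugate to a standard map. So $L_v$ preserves a galaxy.

Suppose that a rigid vertex group $L_v$ preserves no galaxy. Rescaling $Y_U$ by the minimal displacement of its generators gives a nontrivial action on an $\mathbb R$-tree [Pa]. The incident edge groups and the members of $\mathcal H$ in $L_v$ are elliptic. By the consequence of acylindricity above, arc stabilizers are virtually cyclic and satisfy the ascending chain condition. So the action is stable.

By the relative Rips theorem ([BF], theorems 9.5 and 9.6), either $L_v$ preserves a line, or it splits over a virtually cyclic group relative to those subgroups. In the first case it is slender, and in the second it is not rigid. Both are contradictions.

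Choose an invariant galaxy for each vertex of $T$, equivariantly. If the galaxies at the ends of an edge differ, a Dehn twist by a nonstandard power of a central element of the edge group identifies them. After one such twist for each orbit of edges, $L$ preserves a galaxy $\Omega$.

A component of $\Theta$ with infinite stabilizer $H<L$ maps into an $H$-invariant class. If this class is not in $\Omega$, we move it into $\Omega$ by a nonstandard power of a central element of $H$. This is a twist by the kernel of ${}^*M\to{}^*Aut(Q)$.

*Step 3: joining the vertex groups.* Let $L$ be the stabilizer of a vertex $a$ of $S$. If $L$ contains an infinite member of $\mathcal H$, proposition 5.6 gives an $L$-invariant class. It contains the images of all components whose stabilizers are infinite subgroups of $L$. Let $B_a$ be the image of this class under $r_a$. The images of those components lie in $\mathbb F_a$, because they lie in regions with stabilizers in $L$, or are points with infinite stabilizer in $L$. So they lie in $B_a$.

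If $L$ contains no infinite member of $\mathcal H$, then $r_a$ is constant on every region, and hence on every galaxy. So $L$ fixes a point of $\mathbb F_a$, and we take this point as $B_a$.

In either case, $B_a\subset\mathbb F_a$ is $L$-invariant, and it is connected by anchored regions whose stabilizers fix $a$. By lemma 5.5, it contains a fixed point of the group $E$ of each incident edge $e$.

The fixed points of $E$ in $\mathbb F_a$ form a single orbit of ${}^*Z_L(E)$. This holds because two standard tuples that are conjugate in an ultrapower are conjugate in the group itself. So we can twist each end of each edge $e$ so that $o_e\in B_a$, moving the components of $\Theta$ along with their vertex groups. The sets $B_a$ then lie in a single $Q$-invariant class $B$.

Finally, a component with finite stabilizer $E$ has no regions, so it maps to a single $E$-fixed point. By lemma 5.5, $E$ also fixes a point of $B$. An element of ${}^*Z_Q(E)$ moves the component to that point. After these last twists, every $y_v$ lies in $B$. ∎

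We can now prove the main theorem.

**Theorem 5.7.** *Let $G$ be an HHG in which the stabilizer of each domain acts weakly acylindrically on that domain. Then $Aut(G)$ and $Out(G)$ are finitely generated. More generally, $Aut_{\mathcal F}(G)$ is finitely generated for every finite family $\mathcal F$ of f.g. subgroups.*

*Proof:* Let $\alpha\in{}^*Aut_{\mathcal F}(G)$, and choose a diagram for it. We prove that $\alpha$ is tame by induction on the maximal level $k$ of a label, and then on the number of orbits of labels of that level. If every label is a line, proposition 3.1 applies.

Otherwise take $M_1$ and $m$ from theorem 5.1. By lemma 4.2, a finite index subgroup of $M_1$ is the image of a f.g. subgroup $\widetilde M_1<\widetilde M$. After multiplying $m$ by a standard element, which preserves the conclusion of theorem 5.1, we may lift it to ${}^*\widetilde M_1$.

By proposition 4.3, $\tau_m$ is tame and $\alpha\tau_m$ has a simpler diagram. So $\alpha$ is tame. ∎

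**Corollary 5.8.** *$Out(G)$ is f.g. in each of the following cases.*

(i) *$G$ satisfies the hypotheses of theorem 2.8 or theorem 3.2 of [Se2].*

(ii) *$G$ acts geometrically on a CAT(0) cube complex, and a finite index subgroup acts freely with special quotient.*

*Proof:* The hypotheses in (i) include ours, at least on a finite index subgroup. Weak acylindricity passes from a finite index subgroup to the whole acting group.

For (ii), use the smallest factor system, which is $G$-invariant ([BHS1], [HS]). In the special subgroup, the stabilizer of a parallelism class acts on the corresponding subcomplex through a proper action, as it does in the ambient right-angled Artin group. Modulo its kernel, it therefore acts acylindrically on the associated hyperbolic space ([BHS1], theorem 14.3). ∎

Our argument leaves two questions open.

**Question 1.** *Is $Out(G)$ f.g. for every HHG?* Without weak acylindricity, the action of $N_U$ on $F_U$ need not be discrete, so $Q_U$ would have to be replaced by a locally compact group.

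**Question 2.** *Under the hypothesis of theorem 5.7, is $Out(G)$ finitely presented?*
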